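\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{ex}[defin]{Example}
\newtheorem{obs}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{theo}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\dias}{dias}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MinVol}{MinVol}

\title{Thin actions on CAT(0)-spaces which do not collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cavallucci and Sambusetti proved that a sufficiently thin action on a packed CAT(0)-space of dimension at most $2$ can be made arbitrarily thin by deforming the metric, and asked about higher dimensions. We show that this fails in every dimension $\geq 3$, and that it fails for closed Riemannian manifolds in every dimension $\geq 5$. As a consequence, the minimal volume taken over metrics with $-1\leq K\leq 0$ has arbitrarily small positive values: the analogue of Gromov's gap conjecture within nonpositive curvature is false.
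\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete group of isometries of a metric space $X$. The \emph{diastole} of the action is
$$\dias(\Gamma,X)=\sup_{x\in X}\ \inf_{g\in\Gamma\setminus\{1\}} d(x,gx),$$
and the action is \emph{$\varepsilon$-thin} if this number is less than $\varepsilon$. For the fundamental group of a closed manifold with $-1\leq K<0$, the Margulis--Heintze Lemma bounds the diastole from below in terms of the dimension, see \cite{BGS85}. Once the curvature is allowed to vanish there is no such bound.

\begin{ex}[\cite{Gro78}]
\label{ex-graph}
Take two copies of $F\times S^1$, where $F$ is a nonpositively curved surface with a flat collar at its only boundary circle, and both $\partial F$ and $S^1$ have length $\ell$. Glue them along the boundary, exchanging the two circles. The diastole is at most $\ell$, and one can let $\ell\to 0$ keeping $-1\leq K\leq 0$.
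\end{ex}

Buyalo \cite{Buy90}, in low dimensions, and Cao, Cheeger and Rong \cite{CCR01}, in general, showed that all sufficiently thin closed manifolds with $-1\leq K\leq 0$ resemble this example. They are covered by pieces with a local Euclidean factor, and these pieces carry compatible local torus actions. It follows that their minimal volume
$$\MinVol(M)=\inf\{\vol(M,g) : |K_g|\leq 1\}$$
is zero. This is an instance of Gromov's \emph{gap conjecture} \cite{Gro82}, which predicts that a sufficiently small minimal volume must vanish. However, the metrics that collapse $M$ along the tori are not in general nonpositively curved.

Cavallucci and Sambusetti \cite{CS22} extended the decomposition to singular spaces, replacing the lower curvature bound by a packing condition. We write $\mathcal C(P_0,r_0)$ for the class of proper, geodesically complete CAT(0)-spaces which are $P_0$-packed at scale $r_0$, and $\varepsilon_0=\varepsilon_0(P_0,r_0)$ for its Margulis constant (see Section \ref{sec-packing}). Call an action of $\Gamma$ on $X$ \emph{collapsible} if there is a sequence of $\Gamma$-invariant metrics on $X$, inducing its topology and lying in a single class $\mathcal C(P_0,r_0)$, whose diastoles tend to $0$. In dimension at most $2$, it is shown in \cite{CS22} that every sufficiently thin cocompact action of a torsion-free group is collapsible. The introduction of that paper leaves open whether the same holds in higher dimensions. Our first theorem says that it holds in none of them. Below, $m(d)$ is the constant coming from Bieberbach's theorem in Lemma \ref{lemma-powers}.

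\begin{theorem}
\label{thm-complex}
For every $d\geq 3$ there exist a constant $P(d)$ and torsion-free groups $\Gamma_J$, $J\geq 1$, with the following properties.
\begin{itemize}
\item[(i)] $\Gamma_J$ acts geometrically on a $d$-dimensional space $X_J\in\mathcal C(P(d),\frac1{10})$, and $\dias(\Gamma_J,X_J)\leq 2^{-J}$.
\item[(ii)] For all $P_0,r_0$, every geometric action of $\Gamma_J$ on a space $X\in\mathcal C(P_0,r_0)$ of dimension at most $d$ satisfies
$$\dias(\Gamma_J,X)\geq \frac{\varepsilon_0(P_0,r_0)}{2\,m(d)}\cdot 2^{-J}.$$
\end{itemize}
\end{theorem}

The spaces $X_J$ branch. Our main result is that the phenomenon also occurs in the smooth setting of Buyalo and Cao--Cheeger--Rong, where it cannot be removed even by deforming through singular metrics.

\begin{theorem}
\label{thm-manifold}
For every $n\geq 5$ there exist a constant $C(n)$ and closed smooth $n$-manifolds $M_N$, $N\geq 1$, with the following properties.
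\begin{itemize}
\item[(i)] $M_N$ has a Riemannian metric with $-1\leq K\leq 0$ whose diastole and volume are at most $C(n)/N$.
\item[(ii)] For all $P_0,r_0$, every $\pi_1(M_N)$-invariant metric on $\widetilde M_N$ which induces the manifold topology and belongs to $\mathcal C(P_0,r_0)$ satisfies
$$\dias(\pi_1(M_N),\widetilde M_N)\geq \frac{\varepsilon_0(P_0,r_0)}{m(n)\,N}.$$
\item[(iii)] $\MinVol(M_N)=0$.
\end{itemize}
\end{theorem}

So the infimum of the diastole over metrics with $-1\leq K\leq 0$ on $M_N$ is of order exactly $1/N$. To express this in terms of volume, put
$$\MinVol^-(M)=\inf\{\vol(M,g) : -1\leq K_g\leq 0\}.$$

\begin{corollary}
\label{cor-gap}
For every $n\geq 5$ and $\varepsilon>0$ there is a closed $n$-manifold $M$ with
$$0=\MinVol(M)<\MinVol^-(M)<\varepsilon .$$
\end{corollary}

A variant of the construction shows that the theorem of Cao, Cheeger and Rong has no converse. A nonpositively curved manifold can collapse with bounded curvature and yet obey the Margulis--Heintze Lemma for all of its nonpositively curved metrics.

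\begin{theorem}
\label{thm-never}
For every $n\geq 5$ there is a closed nonpositively curved $n$-manifold $M$ with $\MinVol(M)=0$ such that every metric on $\widetilde M$ as in Theorem \ref{thm-manifold}(ii) has diastole at least $\varepsilon_0(P_0,r_0)$.
\end{theorem}

The proofs exhibit an element $s$ which must be short in any thin action, but which cannot be arbitrarily short. There are three ingredients.
\begin{itemize}
\item[(a)] One model of the group contains an open set whose only flat direction is that of $s$. Then in \emph{every} model a small diastole forces $s$ to be short (Theorem \ref{theo-exposed}).
\item[(b)] Relations in the group fix the ratio between the translation length of $s$ and those of two other elements $a,b$.
\item[(c)] The axes of $a$ and $b$ are forced to come close, so by the Margulis Lemma they are not both short.
\end{itemize}
The degree argument in (a) follows the idea by which Cao, Cheeger and Rong \cite{CCR04} obtain a local splitting from an F-structure. Length identities as in (b) are the known obstruction to nonpositive curvature in \cite{Ger94}, \cite{Lee95} and \cite{BK96}; here they are satisfiable, and serve to fix a scale. For manifolds, the difficulty is that (b) asks for $a$ and $b$ to lie on disjoint hypersurfaces, while (c) asks for their axes to cross. We get both by removing two codimension two submanifolds from a product, an operation related to the one in \cite{AS92}.

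\begin{obs}
Theorem \ref{thm-complex} settles the question of \cite{CS22} in all dimensions, but we do not decide whether Theorem \ref{thm-manifold} has an analogue for $4$-manifolds. Corollary \ref{cor-gap} says nothing about Gromov's original conjecture, which imposes no sign on the curvature. Finally, the diameters of our quotients are unbounded. With a bound on the diameter, collapsing produces a global Euclidean factor, see \cite{CS23} and \cite{CS24}.
\end{obs}

\section{Preliminaries}

Our reference for CAT(0)-spaces is \cite{BH99}. An action is \emph{geometric} if it is isometric, properly discontinuous and cocompact. A geometric action of a torsion-free group is free, and all its non-trivial elements are hyperbolic. For proper CAT(0)-spaces the topological and the geometric dimension agree \cite{Kl99}.

\subsection{Packing and the Margulis constant}
\label{sec-packing}

A space is \emph{$P_0$-packed at scale $r_0$} if no closed ball of radius $3r_0$ contains more than $P_0$ points at mutual distance greater than $r_0$. By volume comparison, all Hadamard $n$-manifolds with $K\geq -1$ lie in one class $\mathcal C(P_0(n),1)$. We use the theorem of Breuillard, Green and Tao in the following form.

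\begin{theo}[\cite{BGT12}, see {\cite[\S 2.3]{CS22}}]
\label{theo-margulis}
There exists $\varepsilon_0=\varepsilon_0(P_0,r_0)>0$ such that, for every geometric action of a group $\Gamma$ on $X\in\mathcal C(P_0,r_0)$ and every $x\in X$, the elements $g$ with $d(x,gx)\leq\varepsilon_0$ generate a virtually abelian group.
\end{theo}

\subsection{Translation lengths}

We write $\ell(g)=\inf_x d(x,gx)$, or $\ell_X(g)$ to specify the space, and $\Min(g)$ for the set where the infimum is attained. The translation length is invariant under conjugation and can be computed on any invariant closed convex subset. For hyperbolic $g$ we have $\ell(g^k)=|k|\,\ell(g)$.

We recall the Flat Torus Theorem \cite[II.7.1, II.7.2]{BH99}. Let $\Gamma$ be torsion-free and act geometrically on a CAT(0)-space. If $A\cong\Z^k$ is a subgroup, then $\bigcap_{g\in A}\Min(g)$ is non-empty and splits as $Y\times\R^k$. The centralizer of $A$ preserves this product and acts on $\R^k$ by translations. A finitely generated virtually abelian subgroup acts cocompactly on a flat.

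\begin{lemma}
\label{lemma-powers}
For every $d$ there is an integer $m(d)\geq1$ with the following property. Let a torsion-free group act geometrically on a \textup{CAT(0)}-space of dimension at most $d$. If $g_0,\dots,g_k$ generate a virtually abelian subgroup, then $\bigcap_i\Min(g_i^{m(d)})\neq\emptyset$.
\end{lemma}

\begin{proof}
The subgroup acts freely and cocompactly on a flat of dimension at most $d$. By Bieberbach's theorem its translations form a normal abelian subgroup of index at most some $I(d)$. For $m(d)=I(d)!$ the elements $g_i^{m(d)}$ therefore commute, and the Flat Torus Theorem applies.
\end{proof}

\begin{lemma}
\label{lemma-tie}
Let a torsion-free group $\Gamma$ act geometrically on a \textup{CAT(0)}-space, and let $a,s\in\Gamma$ commute. Suppose that $z=as^N\neq 1$ centralizes a subgroup $H$, where $N\geq1$, and that $u=as^{-N}$ belongs to $[H,H]$. Then $\ell(a)=N\ell(s)$.
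\end{lemma}

\begin{proof}
The group $H$ preserves $\Min(z)=Y\times\R$ and acts on $\R$ by translations. So $u$ acts as $(u',\mathrm{id})$, and both $zu$ and $zu^{-1}$ have translation length $\sqrt{\ell(u')^2+\ell(z)^2}$. Since $zu=a^2$ and $zu^{-1}=s^{2N}$, the claim follows.
\end{proof}

\subsection{Surfaces with flat collars}

The metric $dr^2+f(r)^2d\theta^2$, with $\theta\in\R/\Z$, has curvature $-f''/f$. A \emph{cusp of length $c$} is the case $f(r)=e^r$, $r\leq\log c$.

\begin{lemma}
\label{lemma-cusp}
There is a universal $\kappa>0$ with the following property. For $0<L\leq c/2$, a cusp of length $c$ can be replaced by a compact rotationally symmetric annulus, of curvature in $[-\kappa,0]$ and area at most $4c$, which agrees with the cusp along the outer circle to infinite order and ends in a flat cylinder of circumference $L$.
\end{lemma}

\begin{proof}
Fix a smooth convex function $\psi$ with $\psi=\frac12$ on $(-\infty,-2]$ and $\psi(r)=e^r$ on $[0,\infty)$, and put $\kappa=\max\psi''/\psi$. Take $f(r)=2L\,\psi(r-\log 2L)$ for $\log 2L-3\leq r\leq\log c$.
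\end{proof}

\section{A lower bound for the diastole in every model}

\begin{defin}
Let a torsion-free group $\Gamma$ act geometrically on a finite-dimensional CAT(0)-space $X_0$. An element $s\in\Gamma$ is \emph{exposed} in $X_0$ if there are convex subsets $U\subseteq Q\subseteq X_0$ such that:
\begin{itemize}
\item[(i)] $Q$ is closed and homeomorphic to a Euclidean space;
\item[(ii)] $U$ is non-empty, open in $X_0$, and isometric to $U'\times\R$, where $U'$ is a Riemannian manifold of negative Ricci curvature;
\item[(iii)] the stabilizer of each line $\{u\}\times\R$ is $\langle s\rangle$.
\end{itemize}
\end{defin}

\begin{theo}
\label{theo-exposed}
Let $s$ be exposed in $X_0$, and put $m=m(\dim X_0)$. For every geometric action of $\Gamma$ on a space $X\in\mathcal C(P_0,r_0)$,
$$\dias(\Gamma,X)\geq\min\{\varepsilon_0,\ \ell_X(s)/m\}.$$
\end{theo}

\begin{proof}
Suppose that $\dias(\Gamma,X)<r\leq\varepsilon_0$. It is enough to prove that $\ell_X(s)<mr$.

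\medskip
\noindent\textbf{Step 1: an equivariant map from $X$ to a union of minimal sets in $X_0$.}

Every point of $X$ lies in an open ball on which some non-trivial element has displacement less than $r$. By cocompactness we get a locally finite cover of $X$ by such balls $B_v$, with corresponding elements $g_v$. It is indexed by a free $\Gamma$-set with finitely many orbits, and we can arrange that $B_{\gamma v}=\gamma B_v$ and $g_{\gamma v}=\gamma g_v\gamma^{-1}$. An equivariant partition of unity gives an equivariant map from $X$ to the nerve $\mathcal N$ of this cover. As $\Gamma$ is torsion-free, it permutes the simplices of $\mathcal N$ freely.

For a simplex $\sigma$ of $\mathcal N$, the elements $g_v$ with $v\in\sigma$ generate a virtually abelian group, by Theorem \ref{theo-margulis}. By Lemma \ref{lemma-powers} the convex set
$$C_\sigma=\bigcap_{v\in\sigma}\Min_{X_0}(g_v^m)$$
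is non-empty. Choose points $p_\sigma\in C_\sigma$ equivariantly. Send the barycentre of $\sigma$ to $p_\sigma$, and extend over the barycentric subdivision by geodesic coning, in order of increasing dimension. The simplex corresponding to a flag $\sigma_0\subset\dots\subset\sigma_k$ is mapped into $C_{\sigma_0}$. We obtain a continuous equivariant map
$$F\colon X\to X_0,\qquad F(X)\subseteq\bigcup_v\Min_{X_0}(g_v^m).$$

\medskip
\noindent\textbf{Step 2: the image of $F$ contains $U$.}

The same nerve construction, with no constraint on the images of the vertices, gives a continuous equivariant map $G\colon X_0\to X$. By cocompactness, $F\circ G$ is at bounded distance from the identity. Let $\pi$ be the nearest point projection onto $Q$. The restriction of $\pi\circ F\circ G$ to $Q$ is at bounded distance from the identity of $Q$, so the geodesic homotopy between them is proper. Hence this restriction has degree one and is onto.

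If $\pi(y)\in U$, then $y=\pi(y)$. Indeed, $U$ is open in $X_0$, so otherwise the segment from $y$ to $\pi(y)$ would meet $Q$ before its endpoint. Therefore $U\subseteq F(X)$.

\medskip
\noindent\textbf{Step 3: some $g_v^m$ is a power of $s$.}

By Baire's theorem there is an element $g=g_v$ such that $\Min_{X_0}(g^m)$ contains a non-empty open set $V\subseteq U$. Fix $x\in V$, and let $\xi$ be the direction at $x$ of the axis of $g^m$. For any other point $y\in V$ off this axis, the axes through $x$ and $y$ bound a flat strip. So every tangent plane containing $\xi$ has zero sectional curvature, and $\mathrm{Ric}(\xi,\xi)=0$. In $U'\times\R$ this forces $\xi$ to be tangent to the factor $\R$.

Geodesics do not branch in $U$, so the axis is a line $\{u\}\times\R$. Thus $g^m=s^k$ with $k\neq0$, and
$$\ell_X(s)\leq|k|\,\ell_X(s)=m\,\ell_X(g)<mr.\qedhere$$
\end{proof}

\section{Thin actions which are not collapsible}

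\subsection{Singular spaces}

We use gluing with a tube \cite[II.11.13]{BH99}. If $A$ and $Z$ are compact and locally CAT(0), with $Z$ possibly disconnected, and the two ends of $A\times[0,1]$ are attached to $Z$ by local isometries, then the result is locally CAT(0) and contains $Z$ as a locally convex subset.

\begin{proof}[Proof of Theorem \ref{thm-complex}]
Put $\delta=2^{-J}$, and let $S_t$ denote a circle of length $t$.

\medskip
\noindent\textbf{Step 1: the construction.}

Let $\Theta$ be the graph with two vertices joined by three edges $e_1,e_2,e_3$ of length $\frac12$. Its fundamental group is free on $a=e_1e_2^{-1}$ and $b=e_2e_3^{-1}$. The elements $a$, $b$ and $ab$ are represented by embedded circles of length $1$. Let $\Sigma$ be a closed hyperbolic surface with a simple closed geodesic of length $\delta$, which we identify with $S_\delta$. Consider the vertex spaces
$$V_*=\Theta\times(S_1)^{d-2}\times S_\delta,\qquad V_j=C_j\times S_\delta\quad(0\leq j\leq J),\qquad V_\infty=C_J\times\Sigma,$$
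where $C_j$ is a circle of length $2^{-j}$. Join them by the following tubes, each the product of a flat $2$-torus with $[0,1]$.
\begin{itemize}
\item[--] For each of the circles $c=a,b,ab$, a tube joins $c\times\{\mathrm{pt}\}\times S_\delta\subset V_*$ to $V_0$, isometrically at both ends.
\item[--] For $j<J$, a tube is attached to $V_j$ by the identity, and to $V_{j+1}$ by the locally isometric double cover $C_j\to C_{j+1}$ times the identity of $S_\delta$.
\item[--] A last tube joins $V_J$ to $C_J\times S_\delta\subset V_\infty$, by the identity at both ends.
\end{itemize}
The result is a compact, locally CAT(0) space of dimension $d$. Let $\Gamma_J$ be its fundamental group and $X_J$ its universal cover.

\medskip
\noindent\textbf{Step 2: proof of (i).}

The space $X_J$ is a tree of convex pieces, namely lifts of vertex spaces and slabs $\R^2\times[0,1]$. The lifts of vertex spaces are geodesically complete. Each boundary plane of a slab also bounds, locally, a three-dimensional half-space outside that slab. This half-space lies in another slab at $V_j$, in the direction of a factor $S_1$ at $V_*$, and in $\R\times\mathbb H^2$ at $V_\infty$. A geodesic arriving from the slab can be continued into it. So $X_J$ is geodesically complete.

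A ball of radius $\frac3{10}$ meets at most one lift of a vertex space, since these are at distance at least $1$ from each other. It also meets a number of slabs bounded in terms of $d$ only. Indeed, the geometry of the lifts of $V_*$ and of their attaching planes is independent of $J$; at most four slabs are attached to a lift of $V_j$; and in a lift of $V_\infty$ the attaching planes are at distance more than $1$ from each other, by the collar lemma \cite[Ch.~4]{Bus92}. The pieces belong to a finite list of isometry types independent of $J$, each with cocompact isometry group. Hence $X_J$ is $P(d)$-packed at scale $\frac1{10}$.

Every point of the quotient lies on a closed geodesic of length $\delta$. This is a copy of $C_J$ in $V_\infty$ and a copy of $S_\delta$ elsewhere. So $\dias(\Gamma_J,X_J)\leq\delta$.

\medskip
\noindent\textbf{Step 3: proof of (ii).}

Let $s$ be the class of the factor $C_J$ of $V_\infty$. It is exposed in $X_J$: take for $Q$ a lift $\R\times\mathbb H^2$ of $V_\infty$, and for $U'$ a disc of $\mathbb H^2$ which avoids the lifts of $S_\delta$.

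Now let $\Gamma_J$ act geometrically on $X\in\mathcal C(P_0,r_0)$, with $\dim X\leq d$. The tubes show that $a$, $b$ and $ab$ are each conjugate to $s^{2^J}$ or to its inverse. So in $X$ we have
$$\ell(a)=\ell(b)=\ell(ab)=\lambda,\qquad\text{where }\lambda=2^J\ell(s).$$
The free group $\langle a,b\rangle$ centralizes $\Z^{d-1}<\pi_1(V_*)$. It therefore preserves a convex subset $Y\times\R^{d-1}$ of $X$, acting by translations on the second factor. The geometric dimension of $Y$ is at most $1$, so $Y$ is a real tree \cite[\S4]{CS22}.

We claim that some $y\in Y$ is moved at most $\lambda$ by both $a$ and $b$. This is clear if $\Min_Y(a)$ meets $\Min_Y(b)$. Otherwise let $\Delta$ be their distance, and let $y\in\Min_Y(a)$ be the point closest to $\Min_Y(b)$. In a tree we have $\ell_Y(ab)=\ell_Y(a)+\ell_Y(b)+2\Delta$ \cite[\S1]{CM87}. Hence
$$d(y,by)=\ell_Y(b)+2\Delta\leq\ell_Y(ab)\leq\lambda,$$
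which proves the claim.

The translation parts of $a$ and $b$ have length at most $\lambda$, so both elements move the point $(y,0)$ by at most $\sqrt2\,\lambda$. Since $\langle a,b\rangle$ is not virtually abelian, Theorem \ref{theo-margulis} gives $\sqrt2\,\lambda>\varepsilon_0$. Thus $\ell(s)>2^{-J}\varepsilon_0/2$, and Theorem \ref{theo-exposed} concludes the proof.
\end{proof}

\subsection{Riemannian manifolds}

The manifolds $M_N$ are glued from two kinds of pieces. The first fixes a ratio of lengths.

\begin{lemma}
\label{lemma-block}
For every $N\geq1$ there is a compact Riemannian $3$-manifold $B_N$, with curvature in $[-\max\{1,\kappa\},0]$ and a product collar at the boundary, such that:
\begin{itemize}
\item[(i)] $\partial B_N$ is the orthogonal product of two circles $a$ and $s$, of lengths $\frac14$ and $\frac1{4N}$;
\item[(ii)] $as^N$ centralizes a subgroup $H<\pi_1(B_N)$ with $as^{-N}\in[H,H]$.
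\end{itemize}
\end{lemma}

\begin{proof}
Glue the opposite sides of a regular ideal $4N$-gon by the translations along its axes of symmetry. The result is a complete orientable hyperbolic surface with one cusp. The rotations of the polygon give a cyclic group of isometries of order $4N$, which acts faithfully on the cusp by rotations. The surface contains an embedded cusp of length $1$ \cite[\S4.4]{Bus92}.

Apply Lemma \ref{lemma-cusp} with $L=\sqrt2/4$. We get a compact orientable surface $F$ with one boundary circle, of length $L$, and a flat collar. It has an isometry $\rho$ of order $2N$ which rotates $\partial F$ by $-L/2N$. Put
$$B_N=(F\times\R)/\langle(\rho,L/2N)\rangle .$$
Its boundary is the quotient of $\R^2$ by the lattice generated by
$$u=(L,0),\qquad s=(-L/2N,\ L/2N).$$
Put $a=u+Ns=(L/2,L/2)$. Then $a,s$ is an orthogonal basis of the lattice with the lengths required in (i). The element $a+Ns=(0,L)$ is the class of the circle in the finite cover $F\times\R/L\Z$ of $B_N$, so it centralizes $H=\pi_1(F)$. The element $a-Ns=u$ is the class of $\partial F$, which is a product of commutators in $H$.
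\end{proof}

The second piece is a product of two manifolds, with two submanifolds removed. We describe the factors first; they depend only on $n\geq5$.

\medskip
\noindent\emph{The surface $\Sigma$.} Take three Euclidean squares of side $\frac18$ arranged in the shape of an L, and identify opposite sides by translations. This gives a surface of genus $2$ with a single cone point, of angle $6\pi$. Smooth the cone point in a small disc by a convex warping function, to get a metric with $K\leq0$ everywhere and $K<0$ somewhere. The horizontal and the vertical line through the centre of the corner square are simple closed geodesics $a$ and $b$ of length $\frac14$. They cross, and each has a flat cylinder as a neighbourhood.

\medskip
\noindent\emph{The manifold $Y$.} By \cite{Mil76} there is a closed hyperbolic manifold of dimension $n-3\geq 2$ containing a connected, embedded, two-sided, non-separating totally geodesic hypersurface. Let $Y$ be the double cover dual to this hypersurface. It contains two disjoint copies $D$ and $E$ of it.

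Near $D$ the metric is $dr^2+\cosh^2(r)\,g_D$. In a small neighbourhood of $D$, replace $\cosh$ by a smooth convex function which is constant near $0$. The curvature stays nonpositive, and $Y$ now contains a product collar $D\times[-3w,3w]$. We choose $w$ so small that the flat cylinders around $a$ and $b$ in $\Sigma$ have half-width at least $2w$. Put
$$Y_0=Y\setminus\big(D\times(-3w,3w)\big).$$
This is a compact connected manifold with totally geodesic boundary, containing $E$ and an open set of curvature $-1$.

The hypersurface $E$ splits $\pi_1(Y_0)$ as an amalgam. The amalgam is non-trivial, because each side of $E$ has a second boundary component and distinct hyperplanes of hyperbolic space are at infinite Hausdorff distance. Take an element which is hyperbolic on the Bass--Serre tree. Its axis is a complete geodesic $\alpha\subset\widetilde Y_0$ which crosses a lift $\widetilde E$ of $E$ transversally.

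\begin{proof}[Proof of Theorem \ref{thm-manifold}]
\mbox{}

\medskip
\noindent\textbf{Step 1: the construction.}

In $\Sigma\times Y$, multiply the flat cylinder around $a$ by $D\times(-3w,0)$, and the flat cylinder around $b$ by $D\times(0,3w)$. These two regions are disjoint. They contain isometric copies of
$$a\times D\times\Delta\qquad\text{and}\qquad b\times D\times\Delta,$$
where $\Delta$ is a Euclidean disc of radius $w$.

The metric of $\Delta$ is $dr^2+(2\pi r)^2d\theta^2$. For small $c>0$ there is a smooth, positive, convex function on $(-\infty,w]$ equal to $2\pi r$ for $r\geq w/2$ and to $ce^r$ for $r\leq0$. Using it as a warping function turns the centre of $\Delta$ into a cusp of length $c$. By Lemma \ref{lemma-cusp}, for each $0<\mu\leq c/2$ we obtain a compact annulus $\Delta_\mu$ with the following properties. It agrees with $\Delta$ near the outer boundary, it ends in a flat cylinder over a circle $S_\mu$ of length $\mu$, it has $K\leq0$, and its curvature and area are bounded independently of $\mu$.

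Replace $\Delta$ by $\Delta_\mu$ in both regions, and call the result $W$. It is a compact nonpositively curved $(n-1)$-manifold, with product collars at its two boundary components $a\times D\times S_\mu$ and $b\times D\times S_\mu$. Let $S$ be a circle of length $\frac1{4N}$. By Lemma \ref{lemma-block}(i), each boundary component of $W\times S$ is isometric to $\partial B_N\times D\times S_\mu$, with $S$ corresponding to the circle $s$. We define
$$M_N=(B_N\times D\times S_\mu)\ \cup\ (W\times S)\ \cup\ (B_N\times D\times S_\mu).$$
The metrics glue smoothly, because they are products near the boundaries.

Write $\Gamma=\pi_1(M_N)$, and let $(X_0,d_0)$ be the Riemannian universal cover. The subset $\Sigma\times Y_0\times S$ of $M_N$ is locally convex. So $X_0$ contains a convex copy of $\widetilde\Sigma\times\widetilde Y_0\times\R$, and $\Gamma$ contains $\pi_1(\Sigma)\times\pi_1(Y_0)\times\langle s\rangle$, where $s$ is the class of $S$. We also write $a,b$ for the elements of $\pi_1(\Sigma)$ which translate two crossing lifts $\tilde a,\tilde b$ of the geodesics $a,b$.

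\medskip
\noindent\textbf{Step 2: proof of (i) and (iii).}

The curvature of $M_N$ is nonpositive and bounded below independently of $N$ and $\mu$. The volume of $W$ is bounded independently of $\mu$. Choose $\mu\leq\frac1{4N}$ so small that $\vol(B_N)\vol(D)\,\mu\leq1/N$. Then the volume of $M_N$ is at most a constant times $1/N$. Every point lies on a closed geodesic which is a copy of $S$ or of $S_\mu$, so the diastole is at most $\frac1{4N}$. Rescaling by a factor that depends only on $n$ gives (i).

The rotations of $S$ act freely on a neighbourhood of $W\times S$, and those of $S_\mu$ act freely on a neighbourhood of the other two pieces. On the overlaps they commute and generate a free action of a $2$-torus. This is a polarized F-structure of positive rank, so $\MinVol(M_N)=0$ by \cite[Theorem 3.1]{CG86}. This proves (iii).

\medskip
From now on $d$ is a metric as in (ii). Translation lengths and minimal sets refer to $d$.

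\medskip
\noindent\textbf{Step 3: $\ell(a)=\ell(b)=N\ell(s)$.}

Move the torus $a\times S$ along a path from the inner boundary of $\Delta_\mu$ to $Y_0$. This shows that the two generators of the corresponding copy of $\partial B_N$ are conjugate in $\Gamma$ to $a$ and $s$. The element $as^N$ is represented by a closed geodesic, so it is non-trivial. Lemmas \ref{lemma-block}(ii) and \ref{lemma-tie} give $\ell(a)=N\ell(s)$. The second copy of $B_N$ gives $\ell(b)=N\ell(s)$.

\medskip
\noindent\textbf{Step 4: $\Min(a)$ meets $\Min(b)$.}

The sets
$$Z_a=\tilde a\times\alpha\times\R,\qquad Z_b=\tilde b\times\widetilde E\times\{0\}$$
are complete totally geodesic submanifolds of $(X_0,d_0)$, of dimensions $3$ and $n-3$. They meet at a point $o$, where their tangent spaces $T_a$ and $T_b$ are complementary.

Let $\pi_a$ be the nearest point projection onto $\Min(a)$ for the metric $d$. It is continuous and commutes with $\langle a\rangle\times\pi_1(Y_0)\times\langle s\rangle$. This group acts cocompactly on $\tilde a\times\widetilde Y_0\times\R$, which contains $Z_a$. Hence $d_0(x,\pi_a(x))$ is bounded on $Z_a$. In the same way, the projection $\pi_b$ onto $\Min(b)$ moves the points of $Z_b$ by a bounded amount.

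Let $\exp\colon T_oX_0\to X_0$ be the exponential map of $d_0$. Its inverse $\log$ is $1$-Lipschitz. So the continuous map
$$T_a\oplus T_b\to T_oX_0,\qquad(\xi,\eta)\mapsto\log\pi_a(\exp\xi)-\log\pi_b(\exp\eta)$$
is at bounded distance from the linear isomorphism $(\xi,\eta)\mapsto\xi-\eta$. By Brouwer's theorem it has a zero. At such a zero, $\pi_a(\exp\xi)=\pi_b(\exp\eta)$ is a point of $\Min(a)\cap\Min(b)$.

\medskip
\noindent\textbf{Step 5: proof of (ii).}

The elements $a$ and $b$ have crossing axes in $\widetilde\Sigma$, so they generate a non-cyclic subgroup of a surface group of genus $2$. This subgroup is not virtually abelian. By Steps 3 and 4 there is a point that both move by exactly $N\ell(s)$. Theorem \ref{theo-margulis} then gives $\ell(s)>\varepsilon_0/N$.

The element $s$ is exposed in $(X_0,d_0)$. To see this, take $Q=X_0$, and let $U'$ be the product of two small balls of negative curvature, one in $\widetilde\Sigma$ and one in the interior of $\widetilde Y_0$. Each line $\{u\}\times\R$ covers an embedded copy of $S$, so its stabilizer is $\langle s\rangle$. Theorem \ref{theo-exposed} now gives (ii).
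\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-gap}]
By Theorem \ref{thm-manifold}(i) we have $\MinVol^-(M_N)\leq C(n)/N$. By (ii), every metric on $M_N$ with $-1\leq K\leq0$ has a point of injectivity radius at least $c(n)/N$, for some $c(n)>0$. The ball of that radius has at least the Euclidean volume, so $\MinVol^-(M_N)>0$. Take $N$ large and use (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-never}]
Take $N=m(n)$ and repeat the construction with the two boundary circles of $B_N$ exchanged. That is, give $S$ the length $N/4$, rescale $B_N$ by the factor $N$, and glue its short circle to $a$ (respectively $b$) and its long circle to $S$. The resulting manifold $M$ is nonpositively curved, and $\MinVol(M)=0$ as in Step 2.

Step 3 now gives $\ell(s)=N\ell(a)=N\ell(b)$, while Step 4 is unchanged. As in Step 5 we get $\ell(a)>\varepsilon_0$, and so $\ell(s)>m(n)\,\varepsilon_0$. By Theorem \ref{theo-exposed} the diastole is at least $\varepsilon_0$.
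\end{proof}

\begin{thebibliography}{BGT12}

\bibitem[AS92]{AS92} U.~Abresch and V.~Schroeder, \emph{Graph manifolds, ends of negatively curved spaces and the hyperbolic 120-cell space}, J. Differential Geom. 35 (1992).

\bibitem[BGS85]{BGS85} W.~Ballmann, M.~Gromov and V.~Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem[BGT12]{BGT12} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bus92]{Bus92} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[Buy90]{Buy90} S.~Buyalo, \emph{Collapsing manifolds of nonpositive curvature I, II}, Leningrad Math. J. 1 (1990).

\bibitem[BK96]{BK96} S.~Buyalo and V.~Kobel'skii, \emph{Geometrization of graph-manifolds II. Isometric geometrization}, St. Petersburg Math. J. 7 (1996).

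\bibitem[CCR01]{CCR01} J.~Cao, J.~Cheeger and X.~Rong, \emph{Splittings and Cr-structures for manifolds with nonpositive sectional curvature}, Invent. Math. 144 (2001).

\bibitem[CCR04]{CCR04} J.~Cao, J.~Cheeger and X.~Rong, \emph{Local splitting structures on nonpositively curved manifolds and semirigidity in dimension 3}, Comm. Anal. Geom. 12 (2004).

\bibitem[CS22]{CS22} N.~Cavallucci and A.~Sambusetti, \emph{Thin actions on CAT(0) spaces}, arXiv:2210.01085.

\bibitem[CS23]{CS23} N.~Cavallucci and A.~Sambusetti, \emph{Finiteness of CAT(0) group actions}, arXiv:2304.10763.

\bibitem[CS24]{CS24} N.~Cavallucci and A.~Sambusetti, \emph{Convergence and collapsing of CAT(0)-lattices}, arXiv:2405.01595.

\bibitem[CG86]{CG86} J.~Cheeger and M.~Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded I}, J. Differential Geom. 23 (1986).

\bibitem[CM87]{CM87} M.~Culler and J.~Morgan, \emph{Group actions on $\R$-trees}, Proc. London Math. Soc. 55 (1987).

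\bibitem[Ger94]{Ger94} S.~Gersten, \emph{The automorphism group of a free group is not a CAT(0) group}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem[Gro78]{Gro78} M.~Gromov, \emph{Manifolds of negative curvature}, J. Differential Geom. 13 (1978).

\bibitem[Gro82]{Gro82} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[Kl99]{Kl99} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).

\bibitem[Lee95]{Lee95} B.~Leeb, \emph{3-manifolds with(out) metrics of nonpositive curvature}, Invent. Math. 122 (1995).

\bibitem[Mil76]{Mil76} J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\end{thebibliography}

\end{document}
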